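# Anderson localisation for band-limited Gaussian and speckle potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Schrödinger operators $H=-\Delta+F(X)$, where $X$ is a stationary Gaussian field whose power spectrum may vanish on open sets. Such a field can be analytic, so that its values on one ball determine it everywhere, and the usual spectral averaging is unavailable. In dimension one we prove that $H$ almost surely has pure point spectrum with exponentially decaying eigenfunctions, at all energies and for every strength of the disorder. In every dimension we prove that the density of states is absolutely continuous. The results cover laser speckle potentials, Gaussian potentials with sinc covariance, and "stealthy" potentials obtained from white noise by a Schwartz filter that removes all low frequencies. The proof replaces monotonicity by a nondegeneracy argument of Malliavin–Hörmander type.

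## 1. Introduction

Localisation is well understood for one-dimensional Schrödinger operators whose potential receives fresh randomness in every bounded interval. Much less is known when the potential is random but so smooth that a bounded piece of it determines the rest. Several standard models of disorder in physics are of this second kind. Consider the operator

$$H=-\Delta+V,\qquad V(x)=F(X(x)),\tag{1.1}$$

on $L^2(\mathbb R^d)$, where $X$ is a stationary Gaussian field with values in $\mathbb R^m$. We ask whether $H$ has pure point spectrum when $d=1$, and whether its density of states is absolutely continuous.

The first proof of localisation, by Goldsheid, Molchanov and Pastur [16], treated potentials $F(X)$ with $X$ a diffusion and relied on Hörmander's theorem. The Markov property was later removed by combining Kotani's theory [25] with spectral averaging [27, 28, 34, 35]. These arguments need a local part of the potential to remain random when everything else is frozen. The same is true of the extensions to nonmonotone models in [5, 36]. For Gaussian potentials in any dimension, localisation at low energies was obtained in [15, 37].

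When the power spectrum of $X$ has compact support, no local randomness remains. The weak-disorder Lyapunov exponent then vanishes to leading order on whole intervals of energies. This led to the prediction of mobility edges in one dimension [19, 20], and of an effective mobility edge for the speckle potential [33] used in the experiment [1]. Higher orders in perturbation theory give a positive exponent [17, 29], and the support theorems of [22, 26] exclude absolutely continuous spectrum. A positive exponent is nevertheless compatible with purely singular continuous spectrum, as the almost Mathieu operator at Liouville frequencies shows. As far as we know, pure point spectrum for these potentials has remained an open problem.

There is a similar gap for the density of states. For Gaussian potentials, absolute continuity at all energies is known under positivity assumptions on the covariance [14, 38]. Without them, the vector field method of [24, 37] applies at low energies. For general bounded potentials, log-Hölder continuity is known when $d\le3$ [4].

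We answer both questions for a class which includes speckle potentials and Gaussian potentials with a spectral gap at the origin. We share the viewpoint of Malliavin nondegeneracy with the proof of Hörmander's theorem for Gaussian noise by Cass, Hairer, Litterer and Tindel [8]; see also [7]. They write the Malliavin covariance as a quadratic form

$$\iint f(x)\cdot f(y)\,R(x-y)\,dx\,dy,\tag{1.2}$$

with $R$ the covariance of the noise. They study this form directly, with no Markov structure, and then pass from $f$ to Lie brackets by pathwise identities. The Malliavin variance of an eigenvalue of (1.1) with eigenfunction $\psi$ is exactly (1.2), with $f=\psi^2\nabla F(X)$. The lower bound on (1.2) in [8] rests on a conditional variance, which is zero for our main examples. Our proof has four steps.

(i) We show that spectrum which stays in a Lebesgue-null set under a deformation of the potential must have zero velocity. This is a spectral form of the Bouleau–Hirsch principle [3], and a variant of the Birman–Solomyak formula [2]. No sign condition on the deformation is needed. A squared gradient was also used in place of monotonicity in [12].

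(ii) In dimension one, we show that a single null set contains the energies with irregular Lyapunov behaviour for all rapidly decaying perturbations of a given potential. We cannot restrict to compactly supported or exponentially decaying perturbations, since no nonzero band-limited function decays that fast. Related stability results appear in [18, 23].

(iii) It follows that on the exceptional energies $f$ annihilates the Cameron–Martin directions. We deduce that $f$ is uncorrelated with the underlying white noise. This is already enough for speckle potentials.

(iv) In general we need a bracket. If the eigenvalue equation is written as a first-order system, the noise field sees $\psi^2$, and its second bracket with the drift sees $|\psi'|^2$. We reach the latter through a flow that stretches the white noise and preserves its law. By (iii), only the kinetic energy survives in the mean velocity of this flow, and it cannot vanish. The computation is a localised virial identity.

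Section 2 collects preliminary facts, and Section 3 states the results. Section 4 gives examples and records what is not covered. Steps (i) and (ii) are carried out in Sections 5 and 6, and steps (iii) and (iv) in Section 7. Section 8 completes the proofs.

## 2. Schrödinger operators and Gaussian potentials

### 2.1. Local spectral measures

A function $w$ is *rapidly decaying* if $|w(x)|\le C_K(1+|x|)^{-K}$ for every $K$. Let $\mathcal V$ be the set of continuous $V:\mathbb R^d\to\mathbb R$ with $|V(x)|\le C(1+|x|)^{1/2}$ for some $C$. For $V\in\mathcal V$, the operator $H_V=-\Delta+V$ is essentially self-adjoint on $C_c^\infty$ [13].

A *box* is a product of bounded open intervals of length at least one. For a box $D$, let $H_V^D$ be the Dirichlet operator and $n_V^D(E)$ the number of its eigenvalues in $(-\infty,E]$. We omit the superscript when $D=\mathbb R^d$.

**Lemma 2.1.** *There are $C,p$, depending only on $d$, with the following property. If $D$ is a box or $\mathbb R^d$, $x\in D$, and $u$ is in the range of $\mathbf 1_{[-M,M]}(H_V^D)$, then*

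$$\|u\|_{C^{1,1/2}(D\cap B(x,1/4))}\le C\Big(1+M+\sup_{B(x,1)}|V|\Big)^p\|u\|_{L^2}.$$

*Proof.* The functions $u_j=(H_V^D)^ju$ satisfy $\|u_j\|_{L^2}\le M^j\|u\|_{L^2}$ and $-\Delta u_j=u_{j+1}-Vu_j$. Reflect them oddly across the faces of $D$ near $x$. Now apply interior $W^{2,r}$ estimates and Sobolev embedding on shrinking balls. The number of steps depends only on $d$, and each step costs a factor $C(1+M+\sup|V|)$. ∎

For a bounded Borel set $B$, take a real orthonormal basis $(u_l)$ of the range of $\mathbf 1_B(H_V^D)$ and put

$$q_V^D(x,B)=\sum_lu_l(x)^2,\qquad k_V^D(x,B)=\sum_l|\nabla u_l(x)|^2 .$$

These are the squared norms of the evaluation maps $u\mapsto u(x)$ and $u\mapsto\nabla u(x)$ on that range. They are continuous in $x$ and are measures in $B$. For $B\subset[-M,M]$,

$$q_V^D(x,B)+k_V^D(x,B)\le C\Big(1+M+\sup_{B(x,1)}|V|\Big)^{2p}.\tag{2.1}$$

If $q_V(\cdot,B)$ or $k_V(\cdot,B)$ vanishes identically, then $\mathbf 1_B(H_V)=0$. We write $q(x,g)=\int g(E)\,q(x,dE)$, and likewise for $k$.

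**Lemma 2.2.** *Let $D_r$ be boxes containing $0$ with $\operatorname{dist}(0,\partial D_r)\to\infty$. Then $q_V^{D_r}(x,g)\to q_V(x,g)$ and $k_V^{D_r}(x,g)\to k_V(x,g)$ for all $x$ and all $g\in C_c(\mathbb R)$.*

*Proof.* Since $C_c^\infty$ is a core, $g(H_V^{D_r})\to g(H_V)$ strongly. By Lemma 2.1, the kernels of these operators and their mixed derivatives $\nabla_x\nabla_y$ are locally bounded and equicontinuous. They therefore converge locally uniformly. ∎

Suppose that $\partial_tV_t=w_t$ on a box $D$. Summing the first-order perturbation formula over the eigenvalues gives

$$\int g(E)\big(n_{V_a}^D-n_{V_b}^D\big)(E)\,dE=\int_a^b\!\int_Dw_t(x)\,q_{V_t}^D(x,g)\,dx\,dt\tag{2.2}$$

for every bounded Borel function $g$ with bounded support.

### 2.2. Gaussian potentials

Let $W^1,\dots,W^m$ be independent white noises on $\mathbb R^d$. Fix a nonzero real kernel $\kappa$ in the Sobolev space $H^\delta(\mathbb R^d)$, for some $\delta>0$, and set

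$$X^i(x)=W^i(\kappa(x-\cdot)).$$

The field $X$ is stationary and ergodic, with power spectrum $|\hat\kappa|^2$. We use its continuous version. Its supremum over a unit ball has Gaussian tails, so almost surely $|X(x)|=O(\sqrt{\log|x|})$ as $|x|\to\infty$.

Throughout, $F:\mathbb R^m\to\mathbb R$ is smooth and nonconstant, and $F$ and each of its derivatives grow at most polynomially. Then $V=F(X)$ belongs to $\mathcal V$ almost surely, and the right-hand side of (2.1) has moments of all orders. The *density of states* is the measure

$$\nu(B)=\mathbb E\,q_V(0,B).$$

### 2.3. Transfer matrices

Let $d=1$. Write $T_V(y,x;E)$ for the matrix which maps $(\psi(x),\psi'(x))$ to $(\psi(y),\psi'(y))$ for solutions of $-\psi''+V\psi=E\psi$. It has determinant one, and for $x\le y$,

$$\log\|T_V(y,x;E)\|\le\int_x^y(1+|E|+|V|).\tag{2.3}$$

By the subadditive ergodic theorem, for each fixed $E$ the quantity $|x|^{-1}\log\|T_V(x,0;E)\|$ converges almost surely as $x\to\pm\infty$. The limit is the Lyapunov exponent $\gamma(E)\ge0$. We use two classical results.

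**Theorem 2.3** (Ruelle [32]). *Let $V\in\mathcal V$ and suppose that $x^{-1}\log\|T_V(x,0;E)\|\to\gamma>0$ as $x\to+\infty$. Then $x^{-1}\log(|\psi(x)|+|\psi'(x)|)$ converges to $-\gamma$ for the nonzero solutions in a one-dimensional subspace, and to $\gamma$ for all other nonzero solutions. The same holds at $-\infty$, with $|x|$ in place of $x$.*

**Theorem 2.4** (Kotani [25]; for unbounded potentials see [6, 21, 30]). *Let $V$ be stationary, ergodic and continuous, and suppose that $\sup_{[0,1]}|V|$ has all moments. Let $G_V(z)$ be the kernel of $(H_V-z)^{-1}$ at $(0,0)$. Then, almost surely, $\operatorname{Re}G_V(E+i0)=0$ for Lebesgue-almost every $E$ with $\gamma(E)=0$.*

## 3. Statement of the main theorems

The first condition describes the frequencies at which the field can be perturbed.

**Condition 1.** There is a nonempty open set $U=-U\subset\mathbb R^d$ such that $|\hat\kappa|^{-2}$ is locally integrable on $U$, and $\hat\kappa=0$ almost everywhere outside $U$.

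Let $\mathcal D_U$ be the space of real Schwartz functions whose Fourier transform has compact support in $U$. Each $h\in\mathcal D_U$ equals $\kappa*\eta$ for some $\eta\in L^2$. By the Cameron–Martin theorem, adding $h$ to one component of $X$ produces an equivalent law.

**Remark 3.1.** Condition 1 holds whenever $\hat\kappa$ is continuous outside a closed null set. It is a version, local in frequency, of Kolmogorov's criterion for a positive conditional variance. It is far weaker than the nondeterminism condition of [8]. When $U$ is bounded, $X$ is an entire function, and its conditional variance given the values outside a ball is zero.

The second condition lists four ways of obtaining nondegeneracy. Case (a) corresponds to the nondegeneracy assumption of [7]. Case (d) is the one which needs a bracket, and it puts no restriction on $U$ or $F$.

**Condition 2.** At least one of the following holds.

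- (a) $U=\mathbb R^d$, and $\nabla F\neq0$ almost everywhere.
- (b) $0\in U$, and $\partial_1F$ has the same strict sign almost everywhere.
- (c) $y\cdot\nabla F(y)$ has the same strict sign for almost every $y$.
- (d) $\kappa$ is a Schwartz function.

**Theorem 3.2** (Localisation). *Let $d=1$ and assume Conditions 1 and 2. Then, almost surely, $H$ has pure point spectrum. Every eigenvalue $E$ satisfies $\gamma(E)>0$, and its eigenfunction satisfies*

$$\lim_{|x|\to\infty}\frac1{|x|}\log\big(|\psi(x)|+|\psi'(x)|\big)=-\gamma(E).$$

**Theorem 3.3** (Density of states). *Let $d\ge1$ and assume Conditions 1 and 2. Then $\nu$ is absolutely continuous with respect to Lebesgue measure.*

## 4. Examples

In each example the coupling $\lambda\neq0$ is arbitrary.

**Example 4.1** (Speckle). Take $m=2$, $F(y)=\lambda|y|^2$ and $\hat\kappa=\mathbf 1_U$, with $U$ a centred interval or ball. Then $V$ is a multiple of the intensity of the complex Gaussian field produced by a uniformly lit aperture. For $d=1$ this is the model of [1, 33]. Case (c) applies, for both signs of $\lambda$. The states above the effective mobility edge are therefore exponentially localised.

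**Example 4.2** (Sinc covariance). Take $m=d=1$, $F(y)=\lambda y$ and $\hat\kappa=\mathbf 1_{(-a,a)}$. The covariance of $V$ is proportional to $\sin(ax)/x$, and case (b) applies.

**Example 4.3** (Stealthy disorder). Let $\hat\kappa$ be smooth, real and even, with compact support not containing the origin, and let $F(y)=\lambda y$. Then the Cameron–Martin space contains no nonzero function of constant sign, so the potential has no monotone direction. When $d=1$, the leading-order Lyapunov exponent vanishes at all sufficiently small positive energies. Case (d) shows that there is no mobility edge. It applies equally to $F(X)$ for every $F$ as in Section 2.2.

**Example 4.4** (Positive power spectrum). Case (d) covers the analytic field with covariance $e^{-|x|^2}$. Case (a) covers the fields with power spectrum $|\xi|^\beta e^{-|\xi|^2}$, $|\beta|<d$, whose correlations may decay arbitrarily slowly.

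**Remark 4.5.** We do not prove dynamical localisation, and we do not treat lattice models. For $F(y)=\lambda y$, a power spectrum having both a gap at the origin and jumps at its edges is not covered by Condition 2.

## 5. An averaging lemma without monotonicity

This section is deterministic. We use the standard spectral averaging inequality [10, 28]. If $A$ is self-adjoint, $w\ge0$ is bounded, $\|e\|=1$ and $B$ is a Borel set, then

$$\int_{-1}^1\big\langle e,\,w^{1/2}\mathbf 1_B(A+sw)\,w^{1/2}e\big\rangle\,ds\le2|B|.\tag{5.1}$$

**Lemma 5.1.** *Fix $M$, $C_0$ and a positive, continuous, rapidly decaying function $w$. Then*

$$\sup\int_B\big|n_V^D-n_{\tilde V}^D\big|\,dE\longrightarrow0\qquad\text{as }|B|\to0,\quad B\subset[-M,M].$$

*The supremum is over all boxes $D$ and all $V,\tilde V\in\mathcal V$ with $|V(x)|\le C_0(1+|x|)^{1/2}$ and $|\tilde V-V|\le w$.*

*Proof.* By the min–max principle, $|n_V^D-n_{\tilde V}^D|\le n_{V-w}^D-n_{V+w}^D$. By (2.2), the integral is therefore at most

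$$\int_{-1}^1\!\int_Dw(x)\,q_{V+sw}^D(x,B)\,dx\,ds.$$

Given $\varepsilon>0$, use (2.1) to choose $L$ so that the region outside $[-L,L]^d$ contributes at most $\varepsilon$.

Cut $[-L,L]^d$ into cubes of side $\ell$. Let $Q$ be the nonempty intersection of one of them with $D$, and let $e_Q$ be the normalisation of $w^{1/2}\mathbf 1_Q$ in $L^2$. The Poincaré inequality gives, for $u\in H^1(Q)$,

$$\int_Qwu^2=\langle e_Q,w^{1/2}u\rangle^2+\min_{c\in\mathbb R}\int_Qw(u-c)^2\le\langle e_Q,w^{1/2}u\rangle^2+C\ell^2\|w\|_\infty\int_Q|\nabla u|^2 .$$

Sum over the sets $Q$ and over an orthonormal basis of the range of $\mathbf 1_B(H_{V+sw}^D)$, and integrate in $s$. By (5.1) and (2.1), the quantity to be estimated is at most

$$2(2L/\ell)^d|B|+C_L\ell^2+\varepsilon .$$

Choose $\ell$ small, and then $|B|$ small. ∎

Fix a smooth function $\varphi:\mathbb R\to\mathbb R$ with $\varphi=0$ on $(-\infty,0]$ and $\varphi=1$ on $[1,\infty)$. We consider families $(V_t)_{t\in[0,1]}$ in $\mathcal V$, with a common growth constant, of one of two types.

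- (A) $\partial_tV_t=w_t$.
- (B) $d=1$, $V_t(x)$ is $C^1$ in $(t,x)$, and $\partial_tV_t=\varphi\,\partial_xV_t+w_t$.

In both cases we require $w_t(x)$ to be jointly continuous and $\sup_t|w_t|$ to be rapidly decaying. The *velocity* of the family is the signed measure, defined on bounded Borel sets, given respectively by

$$v_t(B)=\int w_t\,q_{V_t}(x,B)\,dx,\tag{5.2}$$

$$v_t(B)=\int\Big[\big(w_t-\tfrac12\varphi'''\big)\,q_{V_t}(x,B)+2\varphi'\,k_{V_t}(x,B)\Big]dx.\tag{5.3}$$

**Proposition 5.2.** *Let $(V_t)$ be of type (A) or (B), and let $S\subset\mathbb R$ be a Borel set of Lebesgue measure zero. Then, for almost every $t$, we have $v_t(B)=0$ for all bounded Borel sets $B\subset S$.*

*Proof.* For $r\ge5$, put $D_r(t)=(-r,r)^d$ in case (A) and $D_r(t)=(-r,r-t)$ in case (B). Let $v_t^r$ be the analogue of $v_t$ for the Dirichlet operator on $D_r(t)$. Fix $0\le a<b\le1$ and set

$$\xi_r=n_{V_a}^{D_r(a)}-n_{V_b}^{D_r(b)}.$$

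*Step 1: A finite-volume identity.* We claim that

$$\int_a^bv_t^r(g)\,dt=\int g\,\xi_r\,dE,\qquad g\in C_c(\mathbb R).\tag{5.4}$$

In case (A) this is (2.2). In case (B) the eigenvalues are simple. For an eigenvalue $E(t)$ with normalised eigenfunction $\psi$, Hadamard's formula reads

$$\dot E=\int(\varphi V_t'+w_t)\psi^2\,dx+\psi'(r-t)^2 .$$

Put $J=(\psi')^2+(E-V_t)\psi^2$. The eigenvalue equation gives

$$J'=-V_t'\psi^2,\qquad J=2(\psi')^2-\tfrac12(\psi^2)''.$$

Hence $\int\varphi V_t'\psi^2=-\psi'(r-t)^2+\int\varphi'J$. The boundary terms cancel, and integrating by parts twice more gives

$$\dot E=\int\Big[\big(w_t-\tfrac12\varphi'''\big)\psi^2+2\varphi'(\psi')^2\Big]dx .$$

Multiplying by $g(E(t))$, integrating in $t$ and summing over the eigenvalues proves (5.4).

*Step 2: Uniform integrability.* We claim that $\sup_r\int_B|\xi_r|\to0$ as $|B|\to0$, for $B\subset[-M,M]$. In case (A) this is Lemma 5.1.

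In case (B), insert Dirichlet conditions at $0$ and $3-t$, for $t=a$ and $t=b$. This changes each counting function by at most two. The middle interval has a bounded number of eigenvalues below $M$. On $(-r,0)$, the two potentials differ by $\int_a^bw_t\,dt$. Translate the right-hand intervals to $(3,r)$. Since $\frac d{dt}V_t(x-t)=w_t(x-t)$ there, the translated potentials differ by $\int_a^bw_t(x-t)\,dt$. Lemma 5.1 applies to both outer intervals, and the claim follows.

*Step 3: Passage to the limit.* By Lemma 2.2, (2.1) and dominated convergence, the left-hand side of (5.4) tends to $\int_a^bv_t(g)\,dt$. Let $O\subset(-M,M)$ be open, and take the supremum over $g\in C_c(O)$ with $|g|\le1$. This shows that the total variation of $\int_a^bv_t\,dt$ on $O$ is at most $\sup_r\int_O|\xi_r|$. By Step 2, the measure $\int_a^bv_t\,dt$ is absolutely continuous.

Thus $\int_a^bv_t(S\cap I)\,dt=0$ for all $a<b$ and every bounded interval $I$. For almost every $t$, it follows that $v_t(S\cap I)=0$ for all $I$ with rational endpoints. These intervals determine the restriction of $v_t$ to $S$. ∎

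## 6. Stability of the exceptional energies

In this section $d=1$, and $\gamma$ is the Lyapunov exponent of $F(X)$. For any $V\in\mathcal V$, call $E$ *regular* for $V$ if $\gamma(E)>0$ and

$$\lim_{x\to\pm\infty}|x|^{-1}\log\|T_V(x,0;E)\|=\gamma(E).$$

Let $\mathcal N(V)$ be the set of energies which are not regular. By (2.3), it suffices to take the limits along the integers. The relation $E\in\mathcal N(V)$ is jointly Borel in $(E,V)$, and $\mathcal N(V)$ is unchanged when $V$ is translated.

**Lemma 6.1.** *Under Condition 1, $\gamma(E)>0$ for almost every $E$.*

This is an instance of Kotani's support theorem [22, 26]. A proof is given in the Appendix.

Say that $\tilde V\in\mathcal V$ is *asymptotic* to $V$ if $\tilde V(x)-V(x)$ decays rapidly as $x\to-\infty$ and, for some $c\in\mathbb R$, $\tilde V(x-c)-V(x)$ decays rapidly as $x\to+\infty$.

**Lemma 6.2.** *For every $V\in\mathcal V$ there is a Lebesgue-null Borel set $S_0(V)$ such that $\mathcal N(\tilde V)\subset\mathcal N(V)\cup S_0(V)$ for all $\tilde V$ asymptotic to $V$.*

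*Proof.* We treat the right half-line, the left being similar. Translating $\tilde V$ does not affect its growth rate, so we may assume that $w=\tilde V-V$ decays rapidly. Fix $M$. For $n\ge4$ put $I_n=[\sqrt n,n]$.

Consider the four operators $-\partial_x^2+V$ on $I_n$ with a Dirichlet or Neumann condition at each end. For any one of them, let $E_1<E_2<\cdots$ be the eigenvalues. By the min–max principle,

$$E_j\ge\pi^2(j-1)^2/n^2-C\sqrt n .$$

Hence at most $Cn^2$ eigenvalues lie below $M+1$. Moreover, the sum of $|E_j-E|^{-1}$ over the remaining ones is at most $Cn^2$, for $|E|\le M$.

The set of $E\in[-M,M]$ within distance $n^{-4}$ of an eigenvalue of one of the four operators has measure at most $Cn^{-2}$. By the Borel–Cantelli lemma, for every $E$ outside a null set depending only on $V$, and for all large $n$,

$$\sum_j|E_j-E|^{-1}\le Cn^6\tag{6.1}$$

for all four operators.

Each entry $\tau(E)$ of $T_V(n,\sqrt n;E)$ is an entire function of order $1/2$. Its zeros are simple, and they are the eigenvalues of one of the four operators. Let $\tilde\tau$ and $\tilde E_j$ be the corresponding objects for $\tilde V$. Then $|\tilde E_j-E_j|\le\sup_{I_n}|w|$, and $\tilde\tau(E)/\tau(E)\to1$ as $E\to-\infty$. Hadamard's factorisation therefore gives

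$$\frac{\tilde\tau(E)}{\tau(E)}=\prod_j\Big(1+\frac{\tilde E_j-E_j}{E_j-E}\Big).$$

Since $n^6\sup_{I_n}|w|\to0$, (6.1) shows that this ratio tends to one as $n\to\infty$. Consequently

$$\log\|T_{\tilde V}(n,\sqrt n;E)\|-\log\|T_V(n,\sqrt n;E)\|\to0 .$$

By (2.3), the interval $[0,\sqrt n]$ changes each logarithm by $O(n^{3/4})$. Thus $\log\|T_{\tilde V}(n,0;E)\|-\log\|T_V(n,0;E)\|=o(n)$. Take the union of the null sets over integer $M$ and over both half-lines. ∎

**Corollary 6.3.** *Assume Condition 1. Almost surely, there is a Lebesgue-null Borel set which contains $\mathcal N(\tilde V)$ for every $\tilde V$ asymptotic to $F(X)$.*

*Proof.* By Lemma 6.1, almost every $E$ is almost surely regular for $F(X)$. By Fubini's theorem, $\mathcal N(F(X))$ is almost surely null. Now apply Lemma 6.2. ∎

## 7. Nondegeneracy on the exceptional energies

Assume Condition 1. To treat the two theorems together, let $S(V)$ denote one of the following.

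- (I) A fixed Lebesgue-null Borel set, independent of $V$, with $d\ge1$ arbitrary.
- (II) The set $\mathcal N(V)$, with $d=1$.

Fix a bounded interval $I$. With $V=F(X)$, put

$$q(x)=q_V(x,S(V)\cap I),\qquad k(x)=k_V(x,S(V)\cap I),\qquad f(x)=q(x)\nabla F(X(x)).$$

These fields are measurable functions of $X$. They are continuous in $x$ and jointly stationary with $W$. By (2.1), they have all moments and almost surely grow at most polynomially.

### 7.1. Vanishing of the covariance

**Proposition 7.1.** *For each $i\in\{1,\dots,m\}$, the following hold.*

1. *For every $h\in\mathcal D_U$, almost surely $\int h(x)f^i(x)\,dx=0$.*
2. *For every $\eta\in L^2(\mathbb R^d)$ and every $x$, we have $\mathbb E[f^i(x)W^i(\eta)]=0$.*

*Proof.* Write $\Psi(X)=\int hf^i$. Let $X_t=X+the_i$, where $e_i$ is the $i$th coordinate vector. Almost surely, $V_t=F(X_t)$ is a family of type (A), with $w_t=h\,\partial_iF(X_t)$. Its velocity satisfies

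$$v_t(S(V_t)\cap I)=\Psi(X_t).$$

The sets $S(V_t)$, $t\in[0,1]$, lie in a single null set. This is trivial in case (I), and it is Corollary 6.3 in case (II). By Proposition 5.2, almost surely $\Psi(X_t)=0$ for almost every $t$. By Fubini's theorem, there is a deterministic $t$ with $\Psi(X_t)=0$ almost surely. The laws of $X_t$ and $X$ are equivalent, which proves the first assertion.

For the second, the map $\eta\mapsto\mathbb E[f^i(0)W^i(\eta)]$ is a bounded linear functional on $L^2$. It therefore equals $\int\zeta\eta$ for some $\zeta\in L^2$. By stationarity,

$$\mathbb E[f^i(x)W^i(\eta)]=\int\zeta(y)\,\eta(x+y)\,dy .$$

Multiply the first assertion by $W^i(\eta)$ and take expectations. This gives $\int(h*\zeta)\eta=0$ for all $h\in\mathcal D_U$ and all $\eta\in L^2$. Hence $\hat\zeta=0$ almost everywhere on $U$.

On the other hand, suppose that $\hat\eta=0$ almost everywhere on $U$. Then $W^i(\eta)$ is uncorrelated with the Gaussian field $X$, and so independent of it. Since $f$ is a function of $X$, we get $\int\zeta\eta=0$. Hence $\hat\zeta=0$ almost everywhere outside $U$ as well, and $\zeta=0$. ∎

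### 7.2. The kinetic energy

We now suppose that $\kappa$ is a Schwartz function. We regard $W$ as a random element of $\mathcal S'(\mathbb R^d)^m$, so that $X=\kappa*W$ is defined pathwise.

**Proposition 7.2.** *If $\kappa$ is Schwartz, then $\mathbb E\,k(0)=0$ in case (II).*

*Proof.* Let $\chi_t$ be the flow of the vector field $\varphi$ of Section 5, and set

$$\mathcal U_t\eta=(\chi_t')^{1/2}\,\eta\circ\chi_t .$$

The operators $\mathcal U_t$ form a unitary group on $L^2(\mathbb R)$ with generator $\varphi\partial+\frac12\varphi'$, and they act smoothly on Schwartz space. Define

$$W_t(\eta)=W(\mathcal U_{-t}\eta),\qquad X_t=\kappa*W_t,\qquad V_t=F(X_t).$$

Each $W_t$ has the same law as $W$. Differentiating $X_t(x)=W_t(\kappa(x-\cdot))$ in $t$ gives

$$\partial_tX_t=\varphi\,\partial_xX_t+Y_t,\qquad Y_t(x)=W_t(K(x,\cdot)),\tag{7.1}$$

where

$$K(x,y)=(\varphi(y)-\varphi(x))\,\kappa'(x-y)-\tfrac12\varphi'(y)\,\kappa(x-y).$$

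This kernel vanishes when $x,y<0$ and when $x,y>1$. Elsewhere $|x|+|y|\le|x-y|+2$. Thus $K$ is a Schwartz function on $\mathbb R^2$. The family $(W_t)_{t\in[0,1]}$ is bounded in $\mathcal S'$, so $\sup_t|Y_t|$ decays rapidly.

By (7.1), we have $\frac d{dt}X_t(x)=Y_t(x)$ for $x\le0$, and $\frac d{dt}X_t(x-t)=Y_t(x-t)$ for $x\ge2$. Almost surely, therefore, $X_t(x)=O(\sqrt{\log|x|})$ uniformly in $t$, and every $V_t$ is asymptotic to $V_0$. Moreover, $(V_t)$ is of type (B), with $w_t=\nabla F(X_t)\cdot Y_t$.

Set

$$\Psi(W)=\int\Big[f(x)\cdot Y_0(x)-\tfrac12\varphi'''(x)\,q(x)+2\varphi'(x)\,k(x)\Big]dx .$$

By (5.3), $v_t(\mathcal N(V_t)\cap I)=\Psi(W_t)$. Corollary 6.3 and Proposition 5.2 show that, almost surely, this vanishes for almost every $t$. Since $W_t$ has the law of $W$, we conclude that $\Psi(W)=0$ almost surely.

We now take expectations. This is legitimate because $\int\|K(x,\cdot)\|_{L^2}\,dx<\infty$. The first term has mean zero for each $x$, by Proposition 7.1(2). The second contributes $-\frac12\mathbb E q(0)\int\varphi'''=0$. The third contributes $2\,\mathbb Ek(0)\int\varphi'=2\,\mathbb Ek(0)$. Hence $\mathbb Ek(0)=0$. ∎

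For a deterministic null set, a global dilation can replace the stretching flow. This works in every dimension.

**Proposition 7.3.** *If $\kappa$ is Schwartz, then $\mathbb E\,k(0)=0$ in case (I).*

*Proof.* Let $D_r=(-r,r)^d$ for $r\ge1$, and take $g\in C_c((-M,M))$. Put

$$A(r)=\int g(E)\,\mathbb E\,n_V^{D_r}(E)\,dE .$$

Neumann bracketing on cubes of side between one and two gives $\mathbb E\,n_V^{D_r}(M)\le C_M|D_r|$. Therefore

$$|A(r)|\le C_M|D_r|\,\|g\|_{L^1}.\tag{7.2}$$

The operator $H_V^{D_{sr}}$ is unitarily equivalent to $-s^{-2}\Delta+F(X(s\,\cdot))$ on $D_r$. The field $X(s\,\cdot)$ has the same law as $\kappa_s*W$, where $\kappa_s(x)=s^{d/2}\kappa(sx)$. Set

$$\tilde X=\big(\tfrac d2\kappa+x\cdot\nabla\kappa\big)*W,$$

which is the derivative of $\kappa_s*W$ at $s=1$. Differentiate the eigenvalues in $s$, as in (2.2), using (2.1) to interchange with the expectation. We find that $A$ is locally absolutely continuous, with

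$$rA'(r)=\int_{D_r}\mathbb E\Big[2k_V^{D_r}(x,g)-q_V^{D_r}(x,g)\,\nabla F(X(x))\cdot\tilde X(x)\Big]dx .$$

By (2.1), the integrand is bounded uniformly in $x$ and $r$. By stationarity, Lemma 2.2 and dominated convergence, it tends to

$$\Theta(g)=\mathbb E\Big[2k_V(0,g)-q_V(0,g)\,\nabla F(X(0))\cdot\tilde X(0)\Big]$$

whenever $\operatorname{dist}(x,\partial D_r)\to\infty$. Thus $rA'(r)/|D_r|\to\Theta(g)$, and integration gives $A(r)/|D_r|\to\Theta(g)/d$.

By (7.2), $|\Theta(g)|\le dC_M\|g\|_{L^1}$. The signed measure $\Theta$ therefore vanishes on Lebesgue-null sets. Evaluating it on $S\cap I$ gives

$$2\,\mathbb Ek(0)=\mathbb E[f(0)\cdot\tilde X(0)].$$

The right-hand side is zero by Proposition 7.1(2). ∎

## 8. Localisation and the density of states: The proof of the main theorems

*Step 1: The exceptional set carries no spectrum.* We show that, in both cases (I) and (II),

$$\mathbf 1_{S(V)}(H)=0\quad\text{almost surely.}\tag{8.1}$$

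It is enough to prove, for each bounded interval $I$, that $q(0)=0$ almost surely or that $k(0)=0$ almost surely. Indeed, stationarity and continuity then give $q\equiv0$ or $k\equiv0$, and so $\mathbf 1_{S(V)\cap I}(H)=0$. Since $X(0)$ has a density, a property which holds almost everywhere on $\mathbb R^m$ holds almost surely at $X(0)$. We go through the four cases of Condition 2.

(a) Here $\mathcal D_U$ contains a countable set which is dense in Schwartz space. Proposition 7.1(1) gives $f\equiv0$ almost surely. Since $\nabla F(X(0))\ne0$, we get $q(0)=0$.

(b) Take a nonzero real Schwartz function $h_0$ whose Fourier transform is supported near the origin, so that $h=h_0^2\in\mathcal D_U$. Taking expectations in Proposition 7.1(1) gives $\mathbb E[q(0)\,\partial_1F(X(0))]\int h=0$. As $q\ge0$, this forces $q(0)=0$.

(c) Apply Proposition 7.1(2) with $x=0$ and $\eta=\kappa(-\,\cdot)$, and sum over $i$. This gives $\mathbb E[q(0)\,X(0)\cdot\nabla F(X(0))]=0$, and again $q(0)=0$.

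(d) Propositions 7.2 and 7.3 give $k(0)=0$.

*Step 2: Proof of Theorem 3.3.* If $S$ is a Lebesgue-null Borel set, then (8.1) in case (I) gives $\nu(S)=0$. ∎

*Step 3: Proof of Theorem 3.2.* Fix a realisation with $V\in\mathcal V$ for which (8.1) holds in case (II). Let $\Phi(x,E)$ be the row vector formed by the two fundamental solutions at the origin. The Weyl–Titchmarsh expansion [9] reads

$$q_V(x,dE)=\Phi(x,E)\,P(E)\,\Phi(x,E)^T\,\mu(dE).$$

Here $P(E)$ is a nonnegative matrix of trace one, and $\mu$ has the same null sets as the spectral resolution of $H$.

By (2.1), there is $K$ such that $\int(1+|x|)^{-K}q_V(x,[-M,M])\,dx<\infty$ for every $M$. For $\mu$-almost every $E$, there is consequently a nonzero solution $\psi$ of $-\psi''+V\psi=E\psi$ with $\int(1+|x|)^{-K}\psi^2<\infty$. The equation gives

$$|\psi(x)|+|\psi'(x)|\le C\Big(1+|E|+\sup_{[x,x+1]}|V|\Big)\|\psi\|_{L^2(x,x+1)},$$

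so $\psi$ and $\psi'$ grow at most polynomially.

By (8.1), $\mu$-almost every $E$ is regular. For such $E$, Theorem 2.3 forces $\psi$ to decay at the rate $\gamma(E)>0$ at both ends, and so $E$ is an eigenvalue. Thus $\mu$ is carried by the countable set of eigenvalues, and the spectrum is pure point.

Finally, every eigenvalue is an atom of $\mu$, and is therefore regular by (8.1). Theorem 2.3 gives the stated decay of its eigenfunction. ∎

## Appendix

*Proof of Lemma 6.1.* Let $Z=\{E:\gamma(E)=0\}$. For a locally bounded potential $V$ in the limit point case at both ends, $G_V$ is a nonzero Herglotz function. Call $V$ *admissible* if $\arg G_V(E+i0)=\pi/2$ for almost every $E\in Z$. Boundary values of $G_V$ are finite and nonzero almost everywhere, so Theorem 2.4 says that $F(X)$ is almost surely admissible.

Admissibility passes to limits in $L^1_{\rm loc}$, provided that the limit is also in the limit point case. Indeed, if $V_n\to V$ in this sense, the Weyl discs on each bounded interval converge, and so $G_{V_n}\to G_V$ pointwise on the upper half-plane. The harmonic functions $\arg G_{V_n}$ take values in $[0,\pi]$ and are the Poisson integrals of their boundary values. These boundary values therefore converge weak-$*$ in $L^\infty$.

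Next, $\mathcal D_U$ is dense in $C(\mathbb R)$ for locally uniform convergence. To see this, note that a compactly supported measure annihilating $\mathcal D_U$ has an entire Fourier transform which vanishes on $U$, and so is zero. The support of a centred Gaussian measure is the closure of its Cameron–Martin space. Hence the law of $X$ has full support in $C(\mathbb R,\mathbb R^m)$, and $F(y(\cdot))$ is admissible for every bounded continuous path $y$.

Choose two values $c_0<c_1$ of $F$. The constant potential $c_1$ is admissible. By taking a limit, so is the step potential equal to $c_0$ on $(-\infty,-1)$ and to $c_1$ on $[-1,\infty)$.

For the constant potential, $G(E+i0)$ is positive when $E<c_1$. Thus $Z\cap(-\infty,c_1)$ is null. For the step potential and $E>c_1$, put $\omega_j=\sqrt{E-c_j}$. Then

$$G(E+i0)=\frac i{2\omega_1}\Big(1+\frac{\omega_1-\omega_0}{\omega_1+\omega_0}\,e^{2i\omega_1}\Big).$$

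Its real part vanishes only when $\sin2\omega_1=0$. Thus $Z\cap(c_1,\infty)$ is null as well. ∎
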